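\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\tZ}{\widetilde{\mathfrak Z}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CW}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{c-Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
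\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Denominators in the Bernstein center]{Denominators and explicit elements in the integral Bernstein center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive $p$-adic group, or a finite central extension of one, and let $D$ be the prime-to-$p$ part of its pro-order. We prove that $D$ multiplies the normalization of the integral Bernstein center of $G$ into the center itself. No smaller integer does so if the group is split, simply connected, or an inner form of $\GL_n$. We also embed a ring of Weyl group invariants in the center over $\ZZ[1/p]$, by a single formula valid in all depths. Every finitely generated representation is admissible over this ring, and we compute its action on irreducible representations in each characteristic other than $p$.
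\end{abstract}

\maketitle

\section{Introduction}

Every abelian category is linear over its center, the ring of natural endomorphisms of its objects. For the smooth complex representations of a reductive $p$-adic group $G$, Bernstein and Deligne~\cite{BD} identified this ring with the regular functions on the variety of cuspidal supports. With integral coefficients the center is a subring of theirs, cut out by congruences between different components, and one would like to know which functions belong to it.

Helm~\cite{He} studied this question for $\GL_n(F)$ over $W(k)$, where $k$ is algebraically closed of characteristic $\ell\neq p$. He proved that the center $A$ of a block is reduced, flat and of finite type, determined its $k$-points, and constructed an explicit subalgebra over which $A$ is finite. Helm and Moss~\cite{HM} later described $A$ through Galois representations. For an arbitrary connected reductive group, Dat, Helm, Kurinczuk and Moss~\cite{DHKM1,DHKM2} proved that Hecke algebras over $\ZZ[1/p]$ are finite over finitely generated centers. They use the central elements of Fargues and Scholze~\cite{FS}, whose values on cuspidal representations are not explicit in general. In~\cite{DHKM2} they also compute the center once every prime dividing the pro-order of $G$ has been inverted. Blocks at the remaining primes are studied in~\cite{SeS,HKSS,DF}.

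We prove two results about the center at all primes $\ell\ne p$ simultaneously. Both are uniform in the depth. They hold for every connected reductive group over a nonarchimedean local field and for every finite central extension of such a group, with no condition on $p$.

The first bounds all congruences between Bernstein components. Put $R=\overline{\ZZ}[1/p]$, let $\fZ_R$ be the center over $R$, and let $\tZ$ be the ring of elements of the complex center that are given on each component by a Laurent polynomial with coefficients in $R$. Let $D$ be the least common multiple of the prime-to-$p$ parts of the pro-orders of the compact subgroups of $G$. Theorem~\ref{thm:A} states that
$$D\cdot\tZ\subseteq\fZ_R\subseteq\tZ .$$
Inverting $D$ gives back the description of the center in~\cite{DHKM2}. The integer $D$ is optimal for split groups, simply connected groups, inner forms of $\GL_n$, and their covers (Proposition~\ref{prop:sharp}). For finite groups the analogous statement is part of Jacobinski's conductor formula~\cite{Ja}.

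The second result provides every $G$ with a counterpart of Helm's subalgebra. Let $X$ be the cocharacter lattice of a maximal split torus, $W$ the Weyl group, and $C_\nu=\ZZ[\nu X]^W$. Orthogonal projection, followed by evaluation at a uniformizer, turns $c\in C_\nu$ into a combination $c_M$ of central elements of a Levi subgroup $M$. Theorem~\ref{thm:B} gives one integer $\nu$ such that, for all $c\in C_\nu$, the function
$$z_c:(M,\sigma)\longmapsto\omega_\sigma(c_M)$$
lies in the center of the whole category $\Rep_{\ZZ[1/p]}(G)$. Here $\omega_\sigma$ is the central character of the cuspidal representation $\sigma$. The same formula gives the action of $z_c$ on modular representations. Consequently the center $A$ of any block over $W(k)$ is finite over $W(k)\otimes C_\nu$, and it contains $D$ times its normalization (Corollary~\ref{cor:blocks}). In particular we recover the finiteness theorem of~\cite{DHKM1,DHKM2} without using~\cite{FS}.

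The proofs use a generating family of projectives, induced from representations of the groups $G_{x,0+}$ that we call balanced (Sections~\ref{sec:proj} and~\ref{sec:finite}). This part is close to earlier work. Complex types for linear groups have recently been constructed without tameness hypotheses in~\cite{T1,T2,T3}. The last two papers use a condition called opposition, which is of the same kind as ours, and we claim no novelty for complex types. We give full proofs because we need integral coefficients and covers. We follow Dat~\cite{Da} in passing from an integral theorem of Howlett--Lehrer type~\cite{HL} to Jacquet modules, and we borrow ideas of Moy--Prasad~\cite{MP} and Serre~\cite{Se}.

Theorem~\ref{thm:A} then follows by Fourier inversion on a compact subgroup. For Theorem~\ref{thm:B}, induction on the rank shows that the relevant Hecke operator is integral outside one compact subgroup, much as in Helm's construction. Its restriction to that subgroup lies in a $\QQ$-vector space of bounded dimension (Section~\ref{sec:end}), and this is what makes $\nu$ independent of the depth.

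We make no attempt to find the least $\nu$, and we prove optimality of $D$ only for the groups listed above. Helm's description of the $k$-points has no literal analogue in general, because supercuspidal support need not be unique~\cite{DD}.

Throughout, representations are smooth, $R=\overline\ZZ[1/p]\subset\CC$, and $\Irr(K)$ denotes the set of irreducible complex representations of a compact group $K$.

\section{The Bernstein center of $\Rep_\CC(G)$}\label{sec:BD}

Let $F$ be a nonarchimedean local field with uniformizer $\varpi$ and residue field $\FF_q$ of characteristic $p$. Let $\mathbf G$ be a connected reductive $F$-group, and $G\to\mathbf G(F)$ a topological central extension with finite kernel $\mu$. Parabolic and Levi subgroups of $G$ are defined as preimages. Unipotent radicals have canonical lifts, compatible with conjugation and inclusion~\cite[Appendix I]{MW}, so we have normalized functors $i_P$ and $r_P$. A representation, over any ring, is \emph{cuspidal} if its proper Jacquet modules vanish. We write $M^1$ for the common kernel of the absolute values of the rational characters of $M$.

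Haar measures are chosen so that open pro-$p$ subgroups have volume in $p^\ZZ$. Put $\CH=C_c^\infty(G,R)$. For $\ZZ[1/p]\subset\OO\subset\CC$, the center $\fZ_\OO$ of $\Rep_\OO(G)$ is the ring of $z\in\fZ_\CC$ that preserve $C_c^\infty(G,\OO)$. We use the standard complex theory freely; see~\cite{FP} for covers. In particular:

\begin{theorem}[\cite{BD}]\label{thm:BD}
The ring $\fZ_\CC$ consists of the conjugation invariant functions $z$ on cuspidal pairs $(M,\sigma)$ such that each function $\omega\mapsto z(M,\sigma\otimes\omega)$ on unramified characters is given by an element $z_\sigma\in\CC[M/M^1]$. If $P$ has Levi factor $M$, and $z^M$ is the restriction of $z$ to the cuspidal pairs of $M$, then $z$ acts on $i_P\Sigma$ and on $r_PV$ through $z^M$.
\end{theorem}

\begin{definition}
Let $\tZ$ be the ring of $z\in\fZ_\CC$ such that $z_\sigma\in R[M/M^1]$ whenever $\omega_\sigma$ has finite order.
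\end{definition}

Let $A_M$ be the split center of the algebraic group underlying $M$. Put $\fa_M=X_*(A_M)\otimes\RR$ and $\Lambda_M=2|\mu|X_*(A_M)$. Send $2|\mu|\lambda$ to the $2|\mu|$-th power of any lift of $\lambda(\varpi)$. Commutators of these lifts with elements of $M$ lie in $\mu$, so this embeds $\Lambda_M$ as a central subgroup of $M$, compatibly with conjugation.

Fix a maximal split torus $S$, with cocharacter lattice $X$ and Weyl group $W$. For $\nu$ a positive multiple of $\nu_0=2|\mu||W|$ put $C_\nu=\ZZ[\nu X]^W\subset C_{\nu_0}$. If $M$ contains the preimage of $S$, the orthogonal projection onto $\fa_M$ is the average over $W_M$, so it maps $\nu_0X$ into $\Lambda_M$. Let $c_M\in\ZZ[\Lambda_M]$ be the image of $c\in C_{\nu_0}$. Theorem~\ref{thm:BD} gives a ring homomorphism
$$C_{\nu_0}\to\tZ,\qquad c\mapsto z_c,\qquad z_c(M,\sigma)=\omega_\sigma(c_M).$$
It is injective, as one sees by taking $M$ minimal. Since $\delta_P^{1/2}$ is rational on $\Lambda_M$, each $z_c$ is fixed by all automorphisms of $\CC$, and hence lies in $\fZ_\QQ$.

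\section{Filtrations and rays}\label{sec:rays}

Let $\CB$ be the enlarged building and $G_x$ the stabilizer of $x\in\CB$. For $r>0$ let $G_{x,r}$ be the unique Sylow pro-$p$ subgroup of the preimage of the Moy--Prasad group. We use an admissible filtration on the minimal Levi subgroup; see~\cite[6.4]{BT}, \cite[I.2]{SS} and~\cite[13.2]{KP}. For $H\subset G$ write $H_x=H\cap G_x$, $H_{x,r}=H\cap G_{x,r}$ and $H_{x+}=H_{x,0+}$. The following properties are standard, and pass to Levi subgroups with the induced filtrations.

\begin{enumerate}
\item[(F1)] The $G_{x,r}$ form a decreasing $G$-equivariant family of open normal subgroups of $G_x$, and $[G_{x+},G_{x,r}]\subset G_{x,r+}$.
\item[(F2)] An apartment with minimal Levi subgroup $M_0$ carries a locally finite family of affine functions $\psi$: the affine roots, and the constants at which the filtration of $M_0$ jumps. The intersection of $G_{x,r}$ with a root group, or with $M_0$, is determined by the set of corresponding $\psi$ with $\psi(x)\ge r$, and grows with this set. For root groups the same holds for $G_x$, with $r=0$. The group $G_{x,r}$ is the product of these intersections, with uniqueness of the factors; the positive and negative nondivisible roots are placed, in any order, on the two sides of $M_0$. Likewise $N_x$ is a product over roots, if $N$ is the radical of a parabolic containing $M_0$.
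\end{enumerate}

The indices $[G_x:G_{x+}]$ have a maximum $b$. The integer $D$ is the least common multiple of their prime-to-$p$ parts, so $\vol(G_x)$ divides $D$ in $\ZZ[1/p]$.

For $r\ge d_0$, with $d_0$ large enough, we define complements $G^\circ_{x,r}$ to $\mu\cap G_{x,r}$ in $G_{x,r}$. Choose a splitting over an open subgroup, and a bounded open subset $\Omega$ of an apartment whose translates under the normalizer cover that apartment. For $r$ large and $x\in\Omega$, the splitting on $\mathbf G(F)_{x,r}$ agrees with the canonical lifts of root groups. It also commutes with conjugation by all $g$ with $gx\in\Omega$, since these lie in a compact set. Its images therefore extend to an equivariant family $G^\circ_{x,r}$. These groups form a basis of neighborhoods of $1$ and contain every $N_{x,r}$. The group $M_0\cap G^\circ_{x,r}$ is locally constant, hence constant, on the apartment of $M_0$.

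A \emph{ray} at $x$ is a geodesic ray $\xi(t)=x+tv$, of any speed. It determines a parabolic $P_\xi$ with radical $N_\xi$, whose roots are those positive on $v$. We write $P_v,N_v$ when an apartment is understood. The germs of rays at $x$ form a cone $T_x$. Any two germs lie in a common apartment, and their sum does not depend on it. Two rays with opposite germs form a line. This line lies in an apartment, and \emph{its Levi subgroup} is the intersection of the two parabolics. If $x\in\CB(L)$ we regard $\fa_L$ as a subset of $T_x$, and call $\zeta\in\fa_L$ \emph{regular} if $L$ is the Levi subgroup of $x+\RR\zeta$.

\begin{enumerate}
\item[(R1)] $N_{\xi,x}$ is transitive on the rays opposite to $\xi$ at $x$. An element of it fixes the germ of such a ray if and only if it lies in $G_{x+}$.
\item[(R2)] $G_{x+}$ acts trivially on $T_x$. It is transitive on the rays with a given germ, and on the lines with a given pair of germs.
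\end{enumerate}

Indeed, $N_\xi$ is transitive on the parabolics opposite to $P_\xi$, and each of its elements fixes $\xi(t)$ for large $t$. So it is transitive on the lines containing $\xi$, and an element carrying one to another fixes $x$. The second part of (R1) and the first part of (R2) follow from (F2). The rest of (R2) follows from (R1).

For a compact subgroup $H$, let $R[H]$ be the algebra of $R$-valued distributions on $H$. Let $e_\eta$ be the central idempotent of $\eta\in\Irr(H)$, and $e_H$ that of the trivial representation. If $H$ is pro-$p$, then $e_\eta\in R[H]$ and $e_\eta R[H]$ is a matrix algebra over $R$. We then say that $\eta$ \emph{occurs} in an $RG$-module $V$ if $e_\eta V\ne0$. In that case every constituent of a restriction of $\eta$ occurs as well.

\section{Construction of projectives}\label{sec:proj}

Let $K=G_{x,r}$, and let $Q=LN$ and $L\bar N$ be opposite parabolics with $x\in\CB(L)$. Write $H_K=H\cap K$. The next lemma is essentially in~\cite[\S2]{Da} and~\cite{CMO}.

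\begin{lemma}\label{lem:iwahori}
\begin{enumerate}
\item For $\tau\in\Irr(L_K)$ there is a unique $\eta=i_L(\tau)\in\Irr(K)$ with $\eta^{N_K}\cong\tau\cong\eta^{\bar N_K}$. Every $\eta$ for which both spaces are nonzero arises in this way, and $e_{N_K}e_{\bar N_K}$ acts on $\eta^{N_K}$ by a power of $p$.
\item The operation $i_L$ is transitive and independent of $Q$. For parabolics $LN$ and $LN'$, the maps $e_{N'_K}:\eta^{N_K}\to\eta^{N'_K}$ are isomorphisms, compatible with composition up to powers of $p$.
\item If $K'=G_{y,r'}\subset K$, with $y\in\CB(L)$, and $\tau'$ is a constituent of $\tau|_{L_{K'}}$, then $i_L(\tau')$ is a constituent of $i_L(\tau)|_{K'}$.
\item Let $\bar n\in\bar N_x$, and let $\phi$ be a character of $K$ trivial on $L_K\bar N_K$. If ${}^{\bar n}i_L(\tau)\otimes\phi$ has nonzero $N_K$-invariants, it is isomorphic to $i_L(\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
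Let $A:\eta\to\eta'$ be $L_K$-equivariant, with $A=e_{N_K}Ae_{N_K}$. Its average over $K$ is its average over $\bar N_K$. By Schur's lemma, $e_{\bar N_K}Ae_{\bar N_K}$ is zero if $\eta\not\cong\eta'$, and is $(\tr A/\dim\eta)e_{\bar N_K}$ if $\eta=\eta'$. Taking for $A$ a projector onto an irreducible summand $\tau$ of $\eta^{N_K}$, we see that $\eta^{\bar N_K}$ embeds in $\tau$. By symmetry the two spaces, when both nonzero, are irreducible and isomorphic, and the scalar is $\dim\tau/\dim\eta$. Taking for $A$ an isomorphism $\eta^{N_K}\to\eta'^{N_K}$ gives uniqueness. Existence holds because $e_{N_K}e_\tau e_{\bar N_K}\neq0$.

Transitivity follows by taking invariants in stages. Adjacent parabolics become opposite in a larger Levi subgroup, so for them (1) gives independence of $Q$ and shows that the two maps are inverse up to a power of $p$. Along a minimal gallery one has $e_{N''_K}e_{N'_K}e_{N_K}=e_{N''_K}e_{N_K}$, and (2) follows. For (3), the operator $e_{N_K}e_{\tau'}e_{\bar N_K}$ is nonzero on $i_L(\tau)$ and has $e_{N_{K'}}e_{\tau'}e_{\bar N_{K'}}$ as a factor. In (4) the $\bar N_K$-invariants are $\tau$, so (1) applies.
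\end{proof}

A \emph{class of level $r$} at $x$ is a $G_{x+}$-orbit $\theta\subset\Irr(G_{x,r})$. Levels $r+$, including $0+$, are allowed. For $r'\ge r$ the constituents of the restrictions to $G_{x,r'}$ form a class $\theta_{r'}$. Let $\Delta(\theta)\subset T_x$ be the cone of germs of rays $\xi$ such that some member of $\theta$ has nonzero $N_{\xi,K}$-invariants. By (R2) the choice of $\xi$ with a given germ is immaterial. We say that $L$ \emph{splits} $\theta$ if $x\in\CB(L)$ and $\theta$ contains some $i_L(\tau)$.

If $L$ splits $\theta$ then $\fa_L\subset\Delta(\theta)$. Conversely, if both germs of a line lie in $\Delta(\theta)$, then its Levi subgroup splits $\theta$, by Lemma~\ref{lem:iwahori}(1) and the decomposition $G_{x+}=\bar N_{x+}Q_{x+}$. If $i_L(\tau)\in\theta$, Lemma~\ref{lem:iwahori}(4) shows that the nonzero $\eta^{N_K}$ with $\eta\in\theta$ make up the class of $\tau$. We denote this class by $\theta_L$. Thus for regular $\zeta\in\fa_L$, a germ $v$ in $\CB(L)$, and small $\epsilon>0$,
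\begin{equation}\label{eq:link}
\zeta+\epsilon v\in\Delta(\theta)\iff v\in\Delta(\theta_L).
\end{equation}

\begin{definition}
A class $\theta$ is \emph{stable} if $\Delta(\theta)=\fa_G$, and \emph{polystable} if it is split by some $L$ with $\theta_L$ stable for $L$. It is \emph{balanced}, and so are its members, if $\theta_{r'}$ is polystable for all $r'\ge r$.
\end{definition}

The contragredient of a balanced representation is balanced. If $\tau$ is balanced, so is $i_L(\tau)$, by Lemma~\ref{lem:iwahori}(2) and (3).

The group $G_{x,r}/G_{x,r+}$ is abelian and centralized by $G_{x+}$. By (F2) it is the direct sum of the images of $M_0$ and of the root groups. If $\phi$ is a character of it and $v\in\fa_L$, let $\phi^v$ be the character that is trivial on $N_{v,K}$ and agrees with $\phi$ on $P_{-v,K}$.

\begin{lemma}\label{lem:twist}
Let $\theta$ have level $r>0$, and suppose that $L$ splits $\theta_{r+}$. Then $\theta$ contains some $i_L(\tau)\otimes\phi$, with $\tau$ lying over $(\theta_{r+})_L$ and $\phi$ as above. For any such pair and any $v\in\fa_L\cap\Delta(\theta)$, it also contains $i_L(\tau)\otimes\phi^v$.
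\end{lemma}
\begin{proof}
Two irreducible representations of $G_{x,r}$ with a common constituent on $G_{x,r+}$ differ by a twist, which gives the first claim. If $v\in\Delta(\theta)$, then ${}^{\bar n}i_L(\tau)\otimes\phi$ has nonzero $N_{v,K}$-invariants for some $\bar n\in N_{-v,x+}$. So does ${}^{\bar n}i_L(\tau)\otimes(\phi/\phi^v)$, which is therefore $i_L(\tau)$ by Lemma~\ref{lem:iwahori}(4). Now twist by $\phi^v$.
\end{proof}

\begin{proposition}\label{prop:convex}
Let $\theta$ be balanced.
\begin{enumerate}
\item Any two elements of $\Delta(\theta)$ lie in $\fa_L$ for some $L$ that splits $\theta$. In particular, each has an opposite in $\Delta(\theta)$.
\item Suppose that $L$ splits $\theta$, that $\zeta\in\fa_L$ is regular, and that $u\in\Delta(\theta)$. Then there are $n\in N_{\zeta,x}$ fixing $\theta$, and $L_1\subset L$ splitting $\theta$, with $nu\in\fa_{L_1}$.
\item If $L$ splits $\theta$, then $\theta_L$ is balanced.
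\end{enumerate}
\end{proposition}
\begin{proof}
For large $r'$ the class $\theta_{r'}$ is trivial on $G^\circ_{x,r'}$, so $\Delta(\theta_{r'})=T_x$ and (1) holds for it. We descend through the jumps, and assume (1) for $\theta_{r+}$. Put $\Delta=\Delta(\theta)$. Given $v,w\in\Delta$, choose $L$ splitting $\theta_{r+}$ with $v,w\in\fa_L$. By Lemma~\ref{lem:twist}, $\theta$ contains some $i_L(\tau)\otimes(\phi^v)^w$. The character $(\phi^v)^w$ is trivial on $N_{v+w,K}$, so $v+w\in\Delta$. Thus $\Delta$ is convex.

We claim that if an interior point of the segment $[v,w]\subset\Delta$ has an opposite in $\Delta$, then $v$ and $w$ lie in a linear subspace of an apartment, with that subspace contained in $\Delta$. We may assume that they span a plane $\Xi$. Subdivide the segment by points $c_0,\dots,c_l$, including the given one, so that no root changes sign inside a subsegment. Suppose that $0<i<l$ and that $c'\in\Delta$ is opposite to $c_i$. By (R1) some $n_i\in N_{c_i,x}$ sends $-c_i$ to $c'$. It fixes $c_{i-1},c_i,c_{i+1}$, so $n_i\Xi\subset\Delta$ by convexity. If $i+1<l$, repeat this with $c_{i+1}$ and its opposite $n_i(-c_{i+1})$. The new element $n_{i+1}$ agrees with $n_i$ on $\pm c_{i+1}$ and $c_i$, hence on all $c_j$ with $j\le i+1$, and it also fixes $c_{i+2}$. Continuing to one end of the segment, and then to the other, proves the claim.

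Now choose $L$ with $\theta_L$ stable, a regular $\zeta\in\fa_L$, and any $w\in\Delta$. By (R1) and (R2), some $g\in N_{\zeta,x}G_{x+}$ carries an apartment containing the germs $\zeta,w$ into $\CB(L)$. It fixes $\zeta+\epsilon w$ for small $\epsilon$, so $\zeta+\epsilon w\in\fa_L$ by~\eqref{eq:link}. By the claim, $w$ has an opposite in $\Delta$. The claim therefore applies to every segment in $\Delta$. The Levi subgroup of a generic line in the resulting subspace is as required in (1).

For (2), take $L'$ splitting $\theta$ with $\zeta,u\in\fa_{L'}$. Choose $g=nk$, with $n\in N_{\zeta,x}$ and $k\in G_{x+}$, carrying the line in $x+\fa_{L'}$ with germ $\zeta$ to the one in $x+\fa_L$. Then $L_1=gL'g^{-1}$ is contained in $L$ and splits ${}^n\theta$. Hence, if $i_L(\tau)\in\theta$, some ${}^{n'n}i_L(\tau)$ with $n'\in N_{\zeta,x+}$ has nonzero $N_{-\zeta,K}$-invariants. Lemma~\ref{lem:iwahori}(4) gives ${}^n\theta=\theta$.

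For (3) it suffices to prove that $\theta_L$ is polystable, since $(\theta_L)_{r'}=(\theta_{r'})_L$. Choose $v\in\Delta(\theta_L)$ whose parabolic in $L$ has least dimension. Apply (2) to $u=\zeta+\epsilon v$, which is fixed by $n$. We find that $v$ has an opposite in $\Delta(\theta_L)$. The Levi subgroup in $L$ of the resulting line splits $\theta_L$, and its class is stable by~\eqref{eq:link} and minimality.
\end{proof}

\begin{theorem}\label{thm:exhaust}
In every nonzero $RG$-module $V$ there occurs a balanced representation of some $G_{x+}$. Consequently the idempotents of these representations generate $\CH$ as a two-sided ideal.
\end{theorem}
\begin{proof}
Choose $d\ge d_0$ such that some $G^\circ_{x,d+}$ has nonzero invariants in $V$. Let $I$ be the set of $s\in[0,d]$ such that, for some $x$, a balanced class of level $s+$ trivial on $G^\circ_{x,d+}$ occurs in $V$. Then $d\in I$. Note that $i_L(\tau)$ is trivial on $G^\circ_{x,d+}$ exactly when $\tau$ is trivial on $L\cap G^\circ_{x,d+}$, by Lemma~\ref{lem:iwahori}(3). This condition on $\tau$, like that of being balanced, is unchanged when $x$ is translated by $\fa_L$.

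We first show that no $s>0$ is a least element of $I$. Let $\theta$ be a class of level $s$ occurring in $V$ such that $\theta_{s+}$ witnesses $s\in I$. Choose $v\in\Delta(\theta)$ with $P_v$ of least dimension. It has an opposite in $\Delta(\theta_{s+})$, so a Levi factor $L$ of $P_v$ splits $\theta_{s+}$. By Lemma~\ref{lem:twist}, $\theta$ contains $i_L(\tau)\otimes\phi$ with $\phi$ trivial on $N_{v,x,s}$. After twisting $\tau$ we may assume that $\phi$ is trivial on $P_{v,x,s}$. The class of $\tau$ is stable by minimality, and hence balanced by Proposition~\ref{prop:convex}(3). For $y=x+\epsilon v$ we have $G_{y,s}=P_{v,x,s}G_{x,s+}\subset\ker\phi$. By Lemma~\ref{lem:iwahori}(3), the balanced representation $i_L(\tau)$ of $G_{y,s}$ occurs in $V$. Finally $G_{y,s}=G_{y,s'+}$ for some $s'<s$.

It remains to show that $s=\inf I$ belongs to $I$. After conjugating, we find a point $x$ of an apartment, and witnesses $\theta$ of level $s'+$ at points $y$ of that apartment, with $(y,s')$ arbitrarily close to $(x,s)$. Put $v=y-x$, and let $L$ be the Levi subgroup of $x+\RR v$. When $(y,s')$ is close enough, $G_{x,s+}\subset G_{y,s'+}$ and $L_{x,s+}=L_{y,s'+}$. Moreover, consider the functions $\psi$ of (F2) together with the zero function. Any two that take the same value in $[0,d]$ at $y$ also agree at $x$, and so have the same derivative along $v$.

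This has two consequences. First, $N_{\pm v,y}\subset G_{y+}$, so by (R1) each of the germs $\pm v$ at $y$ is the only opposite of the other. Second, for $s'<r\le d$ one of the groups $N_{\pm v,y,r}$ lies in $G_{y,r+}$. Now $L$ splits $\theta_{d+}$. If it splits $\theta_{r+}$, then one of $\pm v$ lies in $\Delta(\theta_r)$ by Lemma~\ref{lem:twist}. Both do by Proposition~\ref{prop:convex}(1), so $L$ splits $\theta_r$. Hence $\theta$ contains $i_L(\tau)$ with $\tau$ balanced. By Lemma~\ref{lem:iwahori}(3), the representation $i_L(\tau)$ of $G_{x,s+}$ occurs in $V$. Thus $s\in I$, and $s=0$.

For the last assertion, take for $V$ the quotient of $\CH$ by the ideal in question.
\end{proof}

\begin{proposition}\label{prop:intertwine}
Let $x\neq y$, and let $\eta\in\Irr(G_{x+})$ and $\eta'\in\Irr(G_{y+})$ be balanced, with a common constituent on $H=G_{x+}\cap G_{y+}$. There is a ray from $x$ through $y$, with radical $N$, such that the $N_{y+}$-invariants of $\eta'$ generate $\eta'$ under $H$. In particular $e_{\eta'}\in R[H]e_{N_x}R[G_{y+}]$.
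\end{proposition}
\begin{proof}
Let $u$ and $u'$ be the germs of $[x,y]$ at $x$ and at $y$. We show by descending induction that $u\in\Delta(\eta_r)$ and $u'\in\Delta(\eta'_r)$ for all $r>0$. This is clear for large $r$. Suppose that it holds for $r+$. Then $u'$ has an opposite in $\Delta(\eta'_{r+})$. So the segment extends beyond $y$ to a ray whose radical $N$ satisfies $Y=\eta'^{N_{y,r+}}\ne0$. The space $Y$ is stable under $N_{y+}$, and $G_{y+}=HN_{y+}$, so $Y$ generates $\eta'$ under $H$. A nonzero $H$-map $\eta'\to\eta$ is therefore nonzero on $Y$. Since $N_{x,r}\subset N_{y,r+}$, we get $u\in\Delta(\eta_r)$. The argument for $u'$ is symmetric.

The same construction with $r=0$ gives the required ray. For the last claim use $N_x\subset N_{y+}$, and the fact that a nonzero idempotent of a matrix algebra over $R$ generates the unit ideal.
\end{proof}

\section{Finite group theory}\label{sec:finite}

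Let $K=G_{x+}$, let $\eta\in\Irr(K)$ be balanced, and let $\Gamma$ be its stabilizer in $G_x$. The algebra $\CA=e_\eta R[\Gamma]$ is the tensor product of the matrix algebra $\CM=e_\eta R[K]$ and its centralizer $\CE$. The algebra $\CE$ is graded by $\Gamma/K$, with components of rank one.

Let $\xi$ be a ray with germ $v\in\Delta(\eta)$, and put $N=N_\xi$. By Proposition~\ref{prop:convex}(1), $\eta^{N_K}$ is irreducible under $P_{\xi,K}$. For $n\in N\cap\Gamma$ the element $e_\eta e_{N_K}n$ commutes with $P_{\xi,K}$, so it equals $e_{N_K}\otimes[n]$ for a unique $[n]\in\CE$. The map $n\mapsto[n]$ is a homomorphism from $(N\cap\Gamma)/N_K$ to the homogeneous units of $\CE$. Let $F_v$ be the average of the $[n]$, so that
$$f_\xi:=e_\eta e_{N\cap\Gamma}=e_{N_K}\otimes F_v .$$
By (R2) the idempotent $F_v$ depends only on $v$. For $g\in\Gamma$ and $h\in g\CM$ we have $hF_v=F_{gv}h$. If $N_v\subset N_u$ then $F_uF_v=F_u$.

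\begin{lemma}\label{lem:between}
If $v,w\in\Delta(\eta)$, and $u$ is a positive combination of $v$ and $w$, then $F_wF_uF_v=F_wF_v$.
\end{lemma}
\begin{proof}
Take the rays in $x+\fa_L$, where $L$ splits $\eta$. Write $n\in N_u\cap\Gamma$ as $n_1n_2$, with $n_1\in(N_u\cap N_w)_x$ and $n_2\in(N_u\cap P_{-w})_x\subset N_v$. The conjugate of $\eta$ by $n_1^{-1}$ is isomorphic to its conjugate by $n_2$, so it has nonzero $N_{-w,K}$-invariants. By Lemma~\ref{lem:iwahori}(4), $n_1$ and $n_2$ lie in $\Gamma$. Hence $f_wf_uf_v=f_wf_v$. The same identity holds for the factors in $\CM$, where the product is nonzero by Lemma~\ref{lem:iwahori}(2).
\end{proof}

We now adapt the argument of Howlett and Lehrer~\cite{HL}.

\begin{proposition}\label{prop:HL}
If $L$ splits $\eta$ and $v,w\in\fa_L$ are regular, then $F_v\in\CE F_wF_v$. Equivalently, $f_v\in\CA f_wf_v$.
\end{proposition}
\begin{proof}
The first form implies the second by Lemma~\ref{lem:iwahori}(2). The second implies the first on applying the trace of $\CM$. We argue by induction on $\dim L$, for all $G$ at once.

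By Lemma~\ref{lem:between} we may assume that $P_v$ and $P_w$ are adjacent. They then lie in a parabolic $\hat L\hat N$ and cut out opposite maximal parabolics of $\hat L$. The representation $\hat\eta=\eta^{\hat N_K}$ is balanced, with stabilizer $\hat L\cap\Gamma$. Multiplication by $e_\eta e_{\hat N\cap\Gamma}$ is a multiplicative map $e_{\hat\eta}R[\hat L\cap\Gamma]\to\CA$. By the factorization in the last proof, it sends the two idempotents for $\hat L$ to $f_v$ and $f_w$. We may thus assume that $L$ is maximal, that $v=\zeta$ is orthogonal to $\fa_G$, and that $w=-\zeta$.

Put $\mathcal I=\CE F_{-\zeta}F_\zeta$. Up to a power of $p$, the element $F_\zeta F_{-\zeta}F_\zeta$ of $\mathcal I$ is
$$F_\zeta+\sum_{\bar n\ne1}[\bar n]F_{\bar n^{-1}\zeta}F_\zeta ,$$
where $\bar n$ runs over $(N_{-\zeta}\cap\Gamma)/N_{-\zeta,K}$. By (R1), it suffices to show that $F_uF_\zeta\in\mathcal I$ for every $u\ne\zeta$ in $\Gamma\zeta$. For $n\in N_\zeta\cap\Gamma$ we have $[n]F_uF_\zeta=F_{nu}F_\zeta$. So by Proposition~\ref{prop:convex}(2) we may assume that $u\in\fa_{L_1}$, where $L_1\subset L$ splits $\eta$.

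If $u\in\fa_L$ then $u=-\zeta$, and we are done. Otherwise $u_\pm=\pm\zeta+\epsilon u$ are regular for one and the same proper Levi subgroup of $L$, which splits $\eta$. By induction $F_{u_+}\in\CE F_{u_-}F_{u_+}$. Using Lemma~\ref{lem:between} twice, we obtain
$$F_uF_\zeta=F_uF_{u_+}F_\zeta\in\CE F_{u_-}F_{u_+}F_\zeta=\CE F_{u_-}F_\zeta=\CE F_{u_-}F_{-\zeta}F_\zeta\subset\mathcal I.\qedhere$$
\end{proof}

\begin{theorem}\label{thm:jacquet}
Let $P=MU$ and $M\bar U$ be opposite parabolics, let $x\in\CB(M)$, and let $\tau\in\Irr(M_{x+})$ be balanced. For every $RG$-module $V$, the projection
$$e_{U_{x+}}e_{\bar U_x}e_\tau V\longrightarrow e_\tau V_U$$
is an isomorphism.
\end{theorem}
\begin{proof}
Put $\eta=i_M(\tau)$ and write $P=P_\zeta$. Let $w\in e_\tau V$ be fixed by $\bar U_{x+}$. Then $e_{U_{x+}}w$ is $\eta$-isotypic, by Lemma~\ref{lem:iwahori}(1). Therefore
\begin{equation}\label{eq:cross}
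e_{U_{x+}}w=e_{U_{x+}}e_\eta w,\qquad e_\eta e_{U_x}w=[U_x:U\cap\Gamma]^{-1}f_\zeta w .
\end{equation}
If $w$ is fixed by $\bar U_x$, then $e_\eta w=f_{-\zeta}w$. Proposition~\ref{prop:HL} thus gives the first of the relations
\begin{align*}
e_{U_{x+}}e_{\bar U_x}e_\tau&\in R[G_x]\,e_{U_x}e_{\bar U_x}e_\tau,\\
e_{U_x}e_{\bar U_{x+}}e_\tau&\in e_{U_x}e_{\bar U_x}e_\tau\,R[G_x].
\end{align*}
The second follows by exchanging $U$ with $\bar U$ and $\tau$ with $\tau^\vee$, and applying $g\mapsto g^{-1}$. Both hold at every point $x_t=x+t\zeta$. For small $\epsilon$ we have $U_{x_t+}=U_{x_{t-\epsilon}}$ and $\bar U_{x_t+}=\bar U_{x_{t+\epsilon}}$.

If $w\in e_{\bar U_x}e_\tau V$ vanishes in $V_U$, then $e_{U_{x_t}}w=0$ for large $t$. Applying the first relation at each jump down to $t=0$ gives $e_{U_{x+}}w=0$. This is injectivity. By the second relation, the image of $e_{\bar U_{x_t}}e_\tau V$ in $V_U$ is independent of $t$. These spaces exhaust $e_\tau V$, which gives surjectivity.
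\end{proof}

\begin{corollary}\label{cor:vanish}
Let $\eta\in\Irr(G_{x+})$ be balanced, let $x+\RR v$ be a line, and let $V$ be an $RG$-module with $V_{N_{-v}}=0$. Then $e_\eta e_{N_{v,x}}V=0$. Moreover $e_\eta e_{\eta'}V=0$ for every balanced $\eta'\in\Irr(G_{y+})$, where $y=x+v$.
\end{corollary}
\begin{proof}
For the first claim we may assume that $v\in\Delta(\eta)$. Then $\eta=i_L(\tau)$ for a Levi factor $L$ of $P_v=LN$, with $\tau$ balanced. Up to a power of $p$, the element $e_\eta e_{N_x}$ equals $e_{N_{x+}}e_{\bar N_{x+}}e_{N_x}e_\tau$. This kills $V$ by the theorem, since $\bar N$ is conjugate to $N_{-v}$. If $e_\eta e_{\eta'}\ne0$, then $\eta$ and $\eta'$ have a common constituent on $G_{x+}\cap G_{y+}$. The second claim thus follows from the first and Proposition~\ref{prop:intertwine}.
\end{proof}

\section{Denominators}\label{sec:denom}

Call $\chi\in\Irr(G_x)$ \emph{balanced} if its constituents on $G_{x+}$ are balanced. Call it \emph{cuspidal} if, in addition, $\chi^{N_x}=0$ for the radical $N$ of every proper parabolic. We will embed $\ind_{G_x}^G\chi$, for $\chi$ balanced, in a representation with a lattice that is compactly induced and stable under $\tZ$.

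\begin{lemma}\label{lem:cuspidal}
Let $x\in\CB(M)$ and let $\rho\in\Irr(M_x)$ be cuspidal. Let $M_{[x]}$ be the stabilizer of $x+\fa_M$ in $M$. Let $\tilde\rho\in\Irr(M_{[x]}/\Lambda_M)$ contain $\rho$, and let $\rho^\circ$ be a free $R$-form of $\tilde\rho$. Then $\sigma=\ind_{M_{[x]}}^M\tilde\rho$ is irreducible and cuspidal. The lattice $\ind_{M_x}^M\rho^\circ$ is a direct summand of $(\ind_{M_{[x]}}^M\rho^\circ)\otimes R[M/M^1]$, and it is preserved by $z^M$ for all $z\in\tZ$.
\end{lemma}
\begin{proof}
The restriction of $\tilde\rho$ to $M_x$ is a sum of conjugates of $\rho$, all cuspidal. Suppose that $g\in M$ intertwines $\tilde\rho$ and that $gx\neq x$. By Proposition~\ref{prop:intertwine}, an intertwiner is nonzero on the $N_x$-invariants, where $N$ is the radical in $M$ of a ray from $x$ through $gx$. Hence $N=1$ and $g\in M_{[x]}$. So $\sigma$ is irreducible by Mackey's criterion. It is cuspidal because it has a matrix coefficient with compact support modulo the center.

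Since $M_{[x]}\cap M^1=M_x$, the $M_{[x]}$-module $R[M_{[x]}/M_x]$ is a direct summand of $R[M/M^1]$. Tensoring with $\rho^\circ$ and inducing gives the second claim. Finally $z^M$ acts on $\sigma\otimes\CC[M/M^1]$ by $z_\sigma$, and $\omega_\sigma$ has finite order.
\end{proof}

Let $\rho$ be a representation of $M_x$, free of finite rank over $R$ or $\CC$, whose constituents on $M_{x+}$ are balanced. Let $\mathcal C(\rho)$ be the space of $f\in C_c^\infty(G,\rho)$ with $f(mg)=\rho(m)f(g)$ for $m\in M_x$. The group $G$ acts on it by right translation. For $P=MU$, and $y\in x+\fa_M$ with $U_y=U_{y+}$ and $\bar U_y=\bar U_{y+}$, put
$$\Pi_y^P(\rho)=e_{U_y}e_{\bar U_y}\mathcal C(\rho),$$
where the idempotents act by left translation. Apply Theorem~\ref{thm:jacquet} at $y$ to left translation on $C_c^\infty(G,\rho)$ and to the constituents of $\rho^\vee$, and take invariants under the diagonal action of $M_x$. The operator $e_{U_y}e_{\bar U_y}$ is invertible on its image, so forming this image commutes with taking invariants. Thus integration over $U$ is an isomorphism
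\begin{equation}\label{eq:Phi}
\Phi_y:\Pi^P_y(\rho)\longrightarrow\ind_{M_xU}^G\rho\cong i_P\ind_{M_x}^M\rho .
\end{equation}
Suppose that $y=x+\epsilon\zeta$, where $P=P_\zeta$. Then $U_y=U_x$ and $\bar U_y=\bar U_{x+}$. In this case $\Pi_y^P(\rho)=\ind_{G_x}^G\CL(\rho)$, where $\CL(\rho)$ is the finitely generated module of those functions in $\Pi_y^P(\rho)$ that are supported on $G_x$.

\begin{lemma}\label{lem:embed}
Let $\chi\in\Irr(G_x)$ be balanced. Let $P$ be a parabolic, with radical $U$, minimal subject to $\chi^{U_x}\ne0$. Let $\rho\subset\chi^{U_x}$ be irreducible under $P_x$. Then $P$ has a Levi factor $M$ such that $x\in\CB(M)$, the representation $\rho$ of $M_x$ is cuspidal, and $\chi$ embeds in $\CL(\rho)$.
\end{lemma}
\begin{proof}
Choose $\eta\in\Irr(G_{x+})$ with $e_\eta\rho\ne0$. It is balanced and has nonzero $U_{x+}$-invariants. By Proposition~\ref{prop:convex}, $\eta=i_M(\tau)$ for a Levi factor $M$ and a balanced $\tau$, and $\tau$ occurs in $\rho$. We have $P_x=M_xU_x$ by (R1), and $\rho$ is cuspidal by the minimality of $P$. Since $e_{\bar U_{x+}}e_\eta\rho\ne0$, there is an $M_x$-map $\lambda:\chi\to\rho$ that is nonzero on $e_{\bar U_{x+}}e_{U_x}\chi$. Send $w\in\chi$ to the function $g\mapsto\lambda(e_{\bar U_{x+}}e_{U_x}gw)$ on $G_x$.
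\end{proof}

For $z\in\fZ_\CC$ and $\chi\in\Irr(G_x)$, the function $ze_\chi$ is invariant under conjugation by $G_x$. Its restriction to $G_x$ is therefore $a_\chi(z)e_\chi$ for a scalar $a_\chi(z)$.

\begin{proposition}\label{prop:fourier}
If $z\in\tZ$ and $\chi\in\Irr(G_x)$ is balanced, then $a_\chi(z)\in R$ and
$$\frac{\vol(G_x)}{\dim\chi}\,ze_\chi\in\CH .$$
\end{proposition}
\begin{proof}
Take $\rho$ as in Lemma~\ref{lem:embed} and $\rho^\circ$ as in Lemma~\ref{lem:cuspidal}, and put $\CL=\CL(\rho^\circ)$. By~\eqref{eq:Phi} and Theorem~\ref{thm:BD}, the element $z$ preserves $\ind_{G_x}^G\CL=\bigoplus_{g\in G/G_x}g\CL$. Let $K'$ be an open normal pro-$p$ subgroup of $G_x$ acting trivially on $\CL$. For $g\in G$ define a function on $G_x$ by $h_g(k)=(ze_{K'})(gk)$. If $w\in\CL$, the component of $zw$ in $g\CL$ is $gh_gw$. So $h_g$ preserves $\CL$, and its eigenvalues on $\CL\otimes\CC$ lie in $R$. As this space contains $\chi$, we have $\tr\chi(h_g)\in R$. Now
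$$(ze_\chi)(g)=\frac{\dim\chi}{\vol(G_x)}\tr\chi(h_g),$$
and $a_\chi(z)$ is the eigenvalue of $h_1$ on $\chi$.
\end{proof}

\begin{theorem}\label{thm:A}
We have $D\cdot\tZ\subset\fZ_R\subset\tZ$.
\end{theorem}
\begin{proof}
Let $z\in\tZ$ and let $\eta\in\Irr(G_{x+})$ be balanced. Then $e_\eta=\sum_\chi e_\chi e_\eta$, summed over the $\chi\in\Irr(G_x)$ containing $\eta$. So $Dze_\eta\in\CH$ by Proposition~\ref{prop:fourier}, and $Dz\CH\subset\CH$ by Theorem~\ref{thm:exhaust}.

By Theorem~\ref{thm:exhaust} and Lemma~\ref{lem:embed}, every Bernstein component has a representative $(M,\sigma)$ as in Lemma~\ref{lem:cuspidal}. This $\sigma$ has a free $R$-form $\sigma^\circ$. An element $z\in\fZ_R$ preserves $i_P(\sigma^\circ\otimes R[M/M^1])$ and acts on it by $z_\sigma$. Hence $z_\sigma\in R[M/M^1]$. The other representatives with central character of finite order differ from this one by conjugation and by twists of finite order.
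\end{proof}

\begin{proposition}\label{prop:sharp}
Let $e_0\in\tZ\cap\fZ_\QQ$ be the idempotent of the Bernstein component of the trivial representation. If $D'\in\ZZ$ and $D'e_0\in\fZ_R$, then $D'$ is divisible by the prime-to-$p$ part of the pro-order of the preimage of every parahoric subgroup. In particular $D$ divides $D'$ if $\mathbf G$ is split, semisimple and simply connected, or an inner form of $\GL_n$.
\end{proposition}
\begin{proof}
Let $P_0=M_0U_0$ be a minimal parabolic with $x\in\CB(M_0)$, and put $B=P_{0,x}G_{x+}$. The trivial representation of $G_{x+}$ is balanced. For $\chi\in\Irr(G_x/G_{x+})$, Lemmas~\ref{lem:cuspidal} and~\ref{lem:embed} place $\ind_{G_x}^G\chi$ in a single Bernstein component. This is the component of $e_0$ exactly when $\chi^B\ne0$.

Let $G'_x$ be the product of $M_{0,x}$ and the preimage of the parahoric at $x$. It is normal in $G_x$, and all $G_x$-conjugates of $B$ are $G'_x$-conjugate. So $e_0e_{G_{x+}}$ is the sum of the central idempotents of the constituents of $\Ind_B^{G'_x}1$. A nondegenerate character $\psi$ of $U_{0,x}G_{x+}/G_{x+}$ occurs exactly once in this representation. It occurs in the Steinberg constituent, whose dimension is a power of $p$. Thus $(e_0e_\psi)(1)\in p^\ZZ/\vol(G'_x)$, which proves the first claim.

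For simply connected groups and inner forms of $\GL_n$, every compact subgroup of $\mathbf G(F)$ lies in a parahoric. For split groups, take a hyperspecial point as origin. Then $\mathbf G(F)_x/\mathbf G(F)_{x+}$ has the same order as a subgroup of $\mathbf G(\FF_q)$. This subgroup is generated by the root groups with $\alpha(x)\in\ZZ$ and by the elements of the normalizer of $S$ that fix $x$ modulo $X$. So a hyperspecial point realizes $D$.
\end{proof}

\section{Endomorphisms of $\Pi_y$}\label{sec:end}

The field of definition of a balanced representation grows with its depth. This section shows that the span of the scalars $a_\chi(z_c)$ does not.

\begin{proposition}\label{prop:rational}
There is an integer $m$, depending only on $p$, $b$ and $|W|$, with the following property. For every $x$ and every balanced $\chi\in\Irr(G_x)$, the numbers $a_\chi(z_c)$, for $c\in C_{\nu_0}$, span a $\QQ$-vector space of dimension at most $m$.
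\end{proposition}

We use relations among intertwining operators of the kind found by Morris~\cite{Mo} in depth zero. Consider the eigenvalues of $e_He_{H'}$ in the regular representation, for all pairs of subgroups $H,H'$ of all groups of order at most $b^3$. Let $\KK$ be the number field generated by their square roots, by $\sqrt p$, and by the roots of unity of order $2|W|$. We write $\doteq$ for equality up to a power of $p$.

Fix a cuspidal $\rho\in\Irr(M_x)$, and put $E=x+\fa_M$. The affine roots that are not constant on $E$ define \emph{walls} in $E$, and divide it into \emph{chambers}. We denote a chamber by any of its points $y$. By Lemma~\ref{lem:iwahori}(2), the maps $e_{U'_y}:\Pi^P_y(\rho)\to\Pi_y^{P'}(\rho)$ identify these spaces, up to powers of $p$, with a single representation $\Pi_y$. Put $J_y=M_xG_{y+}$. Then $\Pi_y=\ind_{J_y}^G\rho_y$, where $\rho_y$ consists of the functions supported on $J_y$. The restriction of $\rho_y$ to $G_{y+}$ is obtained by applying $i_M$ to each constituent of $\rho|_{M_{x+}}$, and $\rho_y^{U_y}\cong\rho$ for every $P=MU$.

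Call $P$ \emph{adapted} to $(y,y')$ if $U_y\subset U_{y'}$ and $\bar U_{y'}\subset\bar U_y$. This holds when $y'-y$ is dominant. For such $P$, the idempotent $e_{U_{y'}}$ defines a map $T_{y',y}:\Pi^P_y\to\Pi^P_{y'}$. It satisfies $\Phi_{y'}T_{y',y}=\Phi_y$, so it is an isomorphism. If $P'$ is also adapted, then $(U\cap\bar U')_{y'}\subset U_y$, whence $e_{U'_{y'}}e_{U_{y'}}e_{U_y}=e_{U'_{y'}}e_{U_y}$. Thus $T_{y',y}$ does not depend on $P$. Taking $y''-y$ dominant, we see that
\begin{equation}\label{eq:trans}
T_{y'',y'}T_{y',y}\doteq T_{y'',y}\quad\text{if no wall separates $y'$ from both $y$ and $y''$.}
\end{equation}

Let $\CN$ be the group of $n\in G$ with $nE=E$ and ${}^n\rho\cong\rho$. Then $\CW=\CN/M_x$ is a discrete group of isometries of $E$, and the order of its linear part divides $|W|$. If $n\in\CN$, and $A\in\GL(\rho)$ satisfies $A\rho(h)=\rho(nhn^{-1})A$ for all $h\in M_x$, define an operator on $\mathcal C(\rho)$ by $(\tilde nf)(g)=Af(n^{-1}g)$. These operators form a central extension $\widetilde\CW$ of $\CW$ by $\CC^\times$. They map $\Pi_y$ to $\Pi_{ny}$, and $\tilde nT_{y',y}\doteq T_{ny',ny}\tilde n$. The endomorphism $\tilde nT_{n^{-1}y,y}$ of $\Pi_y$ is supported on $J_ynJ_y$.

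\begin{lemma}\label{lem:support}
If $g$ intertwines $\rho_y$, then $g\in J_y\CN J_y$, and the space of intertwiners has dimension one.
\end{lemma}
\begin{proof}
Let $\CF$ be the chamber of $y$. It lies in a facet, so some apartment contains $\CF$ and $g\CF$. The $J_y$-span of $g\rho_y\subset\Pi_y$ contains $\rho_y$. Hence $e_\eta e_{\eta'}\Pi_y\ne0$ for some constituents $\eta$ of $\rho_y|_{G_{y+}}$ and $\eta'$ of ${}^g\rho_y|_{G_{gy+}}$. These are balanced at all points of $\CF$ and $g\CF$ respectively.

Let $v\in g\CF-\CF$, and let $L$ be the Levi subgroup of $v$. By Corollary~\ref{cor:vanish} we have $(\Pi_y)_{N_{-v}}\ne0$. By~\eqref{eq:Phi}, $\Pi_y$ is induced from a cuspidal representation of $M$, so $\dim\fa_L\le\dim E$. For generic $v$ the space $\fa_L$ contains all of $g\CF-\CF$. Thus $\CF$ and $g\CF$ span the same affine subspace $E'$.

Both $E'$ and $g^{-1}E'$ agree with $E$ near $y$. By (R2), applied to a regular line through $y$, they are $G_{y+}$-conjugate to $E$. We may therefore assume that $gE=E$. Let $P$ be adapted to $(y,gy)$. The $U_{gy}$-invariants of ${}^g\rho_y$ generate it under $J_y\cap J_{gy}$, and an intertwiner sends them into $\rho_y^{U_y}$. So the intertwiners embed in $\Hom_{M_x}({}^g\rho,\rho)$.
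\end{proof}

Each reflection $s\in\CW$ has exactly two lifts $\pm\tilde s$ to $\widetilde\CW$ with square $1$.

\begin{lemma}\label{lem:quadratic}
Let $y,y'$ be adjacent chambers, and put $Y=T_{y,y'}T_{y',y}$. If the reflection $s$ in their common wall lies in $\CW$, then $Y^{\pm1}\in\KK+\KK\tilde sT_{y',y}$. Otherwise $Y\in\KK^\times$.
\end{lemma}
\begin{proof}
Let $o$ be a generic point of the common face, and let $P=P_\zeta$ be adapted to $(y,y')$. Then $U_{y'}=U_o$ and $\bar U_y=\bar U_o$, so $Y\doteq e_{\bar U_o}e_{U_o}$ on $\Pi_y^{\bar P}$. Let $w$ be a nonzero $\tau$-isotypic component, under left translation by $M_{x+}$, of an eigenvector of $Y$. Let $\eta=i_M(\tau)\in\Irr(G_{o+})$. Apply~\eqref{eq:cross} at $o$, for both $P$ and $\bar P$. It shows that $e_\eta w\ne0$, and that the eigenvalue is a power of $p$ times an eigenvalue of $f_{-\zeta}f_\zeta$. It is therefore a power of $p$ times an eigenvalue of $F_{-\zeta}F_\zeta$.

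Put $h=|\Gamma/G_{o+}|\le b$. The elements $[n]$ that define $F_{\pm\zeta}$ have order dividing $h$. Taking determinants on $\CE$, we see that a scalar in the group they generate has order dividing $h^2$. So this group has order at most $h^3$, and the eigenvalues of $Y$ are squares in $\KK$.

The operator $Y$ is supported on $G_o$. Since $o$ is generic, its stabilizer in $\CW$ is $\{1,s\}\cap\CW$. If $s\notin\CW$, Lemma~\ref{lem:support} shows that $Y$ is a scalar. Otherwise $Y$ is a combination of $1$ and $T_s=\tilde sT_{y',y}$. Since $T_s^2\doteq Y$, the invertible operator $T_s$ has a quadratic minimal polynomial, with roots in $\KK$. The claim follows.
\end{proof}

Lift $\Lambda_M$ to $\widetilde\CW$ by taking $A=1$. Let $\CW'\subset\widetilde\CW$ be generated by these lifts and by all the $\pm\tilde s$.

\begin{lemma}\label{lem:scalars}
The scalars in $\CW'$ have order dividing $2|W|$.
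\end{lemma}
\begin{proof}
The reflections of $\CW$ generate a Coxeter group $\CW_0$, and conjugation permutes the pairs $\pm\tilde s$. A Coxeter relation can be written $(st)^{j-1}s=t$, where the left side is a conjugate of $s$ or of $t$. So it holds for the lifts up to sign. We obtain a section $\CW_0\to\widetilde\CW/\{\pm1\}$ compatible with conjugation. The section over $\Lambda_M$ is also compatible with conjugation.

The scalars in $\CW'$ are, up to sign, the values of the ratio $\kappa:\Lambda_M\cap\CW_0\to\CC^\times/\{\pm1\}$ of these two sections. The homomorphism $\kappa$ is invariant under the linear part $W_0$ of $\CW_0$. A translation $\lambda$ in $\CW_0$ is orthogonal to the vectors fixed by $W_0$, so $\sum_{w\in W_0}w\lambda=0$. Hence $\kappa^{|W_0|}=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rational}]
Take $P$, $M$ and $\rho$ as in Lemma~\ref{lem:embed}, and put $y=x+\epsilon\zeta$. For a chamber $y'$, let $\mathcal S_{y'}$ be the $\KK$-span of the maps $\tilde nT_{n^{-1}y',y}:\Pi_y\to\Pi_{y'}$ with $\tilde n\in\CW'$. This family of spaces is stable under composition with $\CW'$.

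We claim that it is also stable under $T_{y'',y'}$ for adjacent $y',y''$. It suffices to consider $T_{y'',y'}T_{y',y}$. If the common wall does not separate $y$ from $y'$, use~\eqref{eq:trans}. If it does, write $T_{y',y}\doteq T_{y',y''}T_{y'',y}$.Lemma~\ref{lem:quadratic} then expresses $T_{y'',y'}T_{y',y}$ in terms of $T_{y'',y}$ and $\tilde sT_{y',y}$. By the same lemma, the family is stable under the inverses of these maps.

For adjacent chambers, $\Phi_{y''}^{-1}\Phi_{y'}$ is $T_{y'',y'}$ or $T_{y',y''}^{-1}$. Under~\eqref{eq:Phi}, an element $\lambda\in\Lambda_M$ acts on $\Pi_y$ by a power of $\sqrt p$ times $\Phi_y^{-1}\Phi_{\lambda y}\tilde\lambda$. Hence every $z_c$ acts on $\Pi_y$ by an element of $\mathcal S_y$.

Now compress to $\CL(\rho)$, by restricting functions to $G_x$. The compression of $\tilde nT_{n^{-1}y,y}$ vanishes unless $n\in G_x$. The stabilizer of $x$ in $\CW$ has order at most $|W|$. So by Lemma~\ref{lem:scalars} the compressions of the $z_c$ lie in a $\KK$-space of dimension at most $|W|$. The compression of $z_c$ acts on $\chi$ by $a_\chi(z_c)$, and we may take $m=|W|[\KK:\QQ]$.
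\end{proof}

\section{Structure of the Bernstein center}\label{sec:structure}

Let $\CJ\subset\CH$ be the annihilator of all cuspidal $RG$-modules. It is the two-sided ideal generated by the elements $\varepsilon=e_{U_{x+}}e_{\bar U_x}e_\tau$ of Theorem~\ref{thm:jacquet} with $P\ne G$. Indeed, these elements lie in $\CJ$, and the quotient of $\CH$ by the ideal they generate is cuspidal, by Theorems~\ref{thm:jacquet} and~\ref{thm:exhaust}.

\begin{lemma}\label{lem:J}
\begin{enumerate}
\item If $\eta\in\Irr(G_{x+})$ is balanced, and $g\in G^1$ does not fix $x$, then $e_\eta ge_\eta\in\CJ$.
\item If $\chi\in\Irr(G_x)$ is balanced and not cuspidal, then $D^2e_\chi\in\CJ$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) we have $gx\notin x+\fa_G$, so Corollary~\ref{cor:vanish} applies. For (2), take a proper parabolic with radical $N$ such that $\chi^{N_x}\ne0$, and a free $R$-form of $\chi$. Finitely generated projective $R$-modules are free. So there are an integral $N_x$-fixed vector $w$ and an integral linear form $w^*$ with $w^*(w)=1$. The function $h(g)=w^*(g^{-1}w)$ on $G_x$ satisfies $h=\sum_\eta e_\eta e_{N_x}h$, summed over the constituents of $\chi$ on $G_{x+}$. Thus $h\in\CJ$ by Corollary~\ref{cor:vanish}. The integral of its conjugates over $G_x$ is $(\vol(G_x)/\dim\chi)^2e_\chi$.
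\end{proof}

\begin{theorem}\label{thm:B}
There is a multiple $\nu$ of $\nu_0$, depending only on $p$, $|\mu|$, $b$ and the relative root datum, such that for all $c\in C_\nu$:
\begin{enumerate}
\item $z_c$ lies in $\fZ_{\ZZ[1/p]}$;
\item for every standard parabolic $P=MU$ and every cuspidal $RM$-module $\Sigma$, the element $z_c$ acts on $i_P\Sigma$ as $i_P(c_M)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We show, by induction on the semisimple rank, that there is such a $\nu$ with
\begin{equation}\label{eq:goal}
(z_c-c_G)\CH\subset\CJ\qquad\text{for all }c\in C_\nu .
\end{equation}
This gives (1), because $z_c\in\fZ_\QQ$ and $R\cap\QQ=\ZZ[1/p]$. It also gives (2) for $P=G$. Assertion (2) for general $P$ follows from the same assertion for $M$. Indeed, $z_c=i_P(z_c^M)$ on $i_P\Sigma$ when $\Sigma$ is a sum of copies of $C_c^\infty(M,R)$, and hence for all $\Sigma$.

Let $\nu_1$ be a multiple of $\nu_0$ that works for all proper Levi subgroups containing the preimage of $S$. For $c\in C_{\nu_1}$, the element $z_c^M$ preserves the lattice $r_P\CH$ in its complexification. Theorem~\ref{thm:jacquet}, applied over $R$ and over $\CC$, then shows that $z_c$ preserves $\varepsilon\CH$ for each generator $\varepsilon$ of $\CJ$. Thus
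\begin{equation}\label{eq:stable}
z_c\CJ\subset\CJ\qquad\text{for all }c\in C_{\nu_1}.
\end{equation}

Put $X'=\nu_1X\cap\fa_G^\perp$ and $C'=\ZZ[X']^W$. Let $\mathfrak m$ be the kernel of the augmentation $C'\to\ZZ$, which is the map $c\mapsto c_G$. For each balanced $\eta\in\Irr(G_{x+})$ put
$$\mathfrak b_\eta=\{c\in\mathfrak m:\ z_ce_\eta\in\CJ\}.$$
By~\eqref{eq:stable} this is an ideal of $C'$. We now bound its index in $\mathfrak m$.

Let $c\in\mathfrak m$. The function $z_c$ on cuspidal pairs is invariant under twisting by unramified characters of $G$, so $z_ce_\eta$ is supported on $G^1$. If $g\in G^1$ does not fix $x$, then
$$(z_ce_\eta)(g)=(z_c\,e_\eta g^{-1}e_\eta)(1)\in R,$$
by Lemma~\ref{lem:J}(1) and~\eqref{eq:stable}. So the restriction $h$ of $z_ce_\eta$ to the complement of $G_x$ lies in $\CH$. Since $h=e_\eta he_\eta$, it even lies in $\CJ$, again by Lemma~\ref{lem:J}(1).

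The restriction of $z_ce_\eta$ to $G_x$ is $\sum_\chi a_\chi(z_c)e_\chi e_\eta$, where $\chi$ runs over the at most $b$ elements of $\Irr(G_x)$ containing $\eta$. If $\chi$ is cuspidal, then so is $\ind_{G_x}^G\chi$ by Lemma~\ref{lem:cuspidal}, and $a_\chi(z_c)=c_G=0$. By Lemma~\ref{lem:J}(2), it follows that $c\in\mathfrak b_\eta$ as soon as every $a_\chi(z_c)$ lies in $D^2R$. By Propositions~\ref{prop:fourier} and~\ref{prop:rational}, the image of $\mathfrak m$ under $c\mapsto a_\chi(z_c)$ is a subgroup of $R$ of rank at most $m$. Its quotient by $D^2$ times itself has order at most $D^{2m}$. Therefore
$$[\mathfrak m:\mathfrak b_\eta]\le D^{2mb}\qquad\text{for all }x\text{ and }\eta .$$

The module $\mathfrak m$ is finitely generated over the finitely generated ring $C'$. So it has only finitely many submodules of index at most $(b!)^{2mb}$. Their intersection $\mathfrak b$ has finite index in $\mathfrak m$ and lies in every $\mathfrak b_\eta$. Let $\mathfrak q\subset C'$ be the annihilator of $\mathfrak m/\mathfrak b$. Since $\ZZ[X']$ is finite over $C'$, the Artin--Rees lemma gives a $j$ with $\mathfrak m\cap\mathfrak q^j\ZZ[X']\subset\mathfrak b$. The ring $\ZZ[X']/\mathfrak q^j\ZZ[X']$ is finite; let $\nu_2$ be the order of its unit group. Then $c-c_G\in\mathfrak b$ for every $c\in\ZZ[\nu_2X']^W$. By Theorem~\ref{thm:exhaust}, this proves~\eqref{eq:goal} for such $c$.

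Finally put $\nu=\nu_1\nu_2|W|$. Then $\nu X\subset(\nu_1X\cap\fa_G)\oplus\nu_2X'$. For $\lambda$ in the first summand, $z_\lambda$ is the action of the central element $\lambda$ of $G$. So~\eqref{eq:goal} holds on all of $C_\nu$.
\end{proof}

An algebraically closed field of characteristic other than $p$ is an $R$-algebra. Over such a field, (2) says that $z_c$ acts by $\omega_\sigma(c_M)$ on every subquotient of $i_P\sigma$, for $\sigma$ irreducible and cuspidal. This holds whether or not $\sigma$ lifts to characteristic zero.

\section{Further results}\label{sec:further}

We now translate the two theorems into statements about blocks. Fix $\nu$ as in Theorem~\ref{thm:B}.

\begin{corollary}\label{cor:finite}
For every commutative $\ZZ[1/p]$-algebra $\OO$, every finitely generated $\OO G$-module is admissible over $\OO\otimes C_\nu$.
\end{corollary}
\begin{proof}
It suffices to show, for each open pro-$p$ subgroup $K$, that the Hecke algebra $\ZZ[1/p][K\backslash G/K]$ is finite over $C_\nu[1/p]$. Only finitely many Bernstein components have $K$-fixed vectors. Choose representatives $(M,\sigma)$ for them as in Lemma~\ref{lem:cuspidal}. These have admissible lattices $\sigma^\circ$ over a finite extension $\OO_1\subset R$ of $\ZZ[1/p]$. The Hecke algebra acts faithfully and $C_\nu$-linearly on
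$$\bigoplus i_P(\sigma^\circ\otimes\OO_1[M/M^1])^K .$$
Each $\OO_1[M/M^1]$ is finite over the noetherian ring $C_\nu[1/p]$. Hence so are this module and its ring of endomorphisms.
\end{proof}

\begin{corollary}\label{cor:blocks}
Let $k$ be algebraically closed of characteristic $\ell\ne p$, and let $\ell^a$ be the largest power of $\ell$ dividing $D$. Then $\Rep_{W(k)}(G)$ is a product of blocks. The center $A$ of each block is reduced, $\ell$-torsion free, and finite over $W(k)\otimes C_\nu$. Its normalization $\tilde A$ satisfies
$$\ell^a\tilde A\subset A .$$
For the groups listed in Proposition~\ref{prop:sharp}, the exponent $a$ cannot be lowered for the block of the trivial representation.
\end{corollary}
\begin{proof}
Fix $d\ge d_0$. In the situation of Proposition~\ref{prop:intertwine}, suppose that $\eta$ is trivial on $G^\circ_{x,d+}$. We have $G^\circ_{y,d+}=(G^\circ_{x,d+}\cap G^\circ_{y,d+})N_{y,d+}$, and an intertwiner $\eta'\to\eta$ is nonzero on the $N_{y+}$-invariants. So $\eta'$ has nonzero $G^\circ_{y,d+}$-invariants, and is therefore trivial on this group. By Theorem~\ref{thm:exhaust}, the $e_{G^\circ_{x,d+}}$ thus generate a direct factor of $\CH$. Its idempotent is fixed by the automorphisms of $\CC$, and so lies in $\fZ_{\ZZ[1/p]}$. The corresponding direct factors of the category exhaust it as $d$ grows.

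The objects of one such factor are generated by their invariants under a single open pro-$p$ subgroup. So the factor is the category of modules over a direct factor of a Hecke algebra. By Corollary~\ref{cor:finite}, its center $A_0$ over $\ZZ[1/p]$ is finite over $C_\nu[1/p]$, and its formation commutes with flat base change.

By Theorem~\ref{thm:BD}, $A_0\otimes\QQ$ is normal. The ring $R[M/M^1]$ is integrally closed in $\CC[M/M^1]$, so the normalization $\tilde A_0$ lies in $\tZ\cap\fZ_\QQ$. Theorem~\ref{thm:A} gives $D\tilde A_0\subset A_0$. The map $\ZZ[1/p]\to W(k)$ is regular, so $\tilde A_0\otimes W(k)$ is the normalization of the reduced ring $A_0\otimes W(k)$. This noetherian ring is a finite product of indecomposable rings, which are the centers of blocks. The last claim follows from Proposition~\ref{prop:sharp}.
\end{proof}

The image of $W(k)\otimes C_\nu$, together with $\ell^a\tilde A$, therefore spans an explicit subalgebra of $A$. The ring $A$ is finite over it, and the two rings agree after inverting $\ell$.

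\begin{example}
For $G=\GL_n(F)$ we have $D=\prod_{i=1}^n(q^i-1)$. So the center of each block in~\cite{He} contains $|\GL_n(\FF_q)|$ times its normalization, and for the principal block the power of $\ell$ in this factor is optimal. The image of $C_\nu$ is generated by the coefficients of a single monic polynomial, together with the inverse of its constant term. On a representation with cuspidal support $\sigma_1\otimes\dots\otimes\sigma_r$, where $\sigma_j$ is a representation of $\GL_{n_j}(F)$, this polynomial specializes to
$$\prod_{j=1}^r\bigl(T-\omega_{\sigma_j}(\varpi)^{\nu/n_j}\bigr)^{n_j}.$$
\end{example}

\end{document}
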